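# Theta constants and infinitely many uniruled ball quotients

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The fourth power of Dedekind's eta function is a cusp form of weight two with a character of order six. Its primitive maps the upper half plane to the elliptic curve with $j=0$. Pulling back the multiplications of this curve gives infinitely many subgroups of finite index in $SL(2,\mathbf Z)$ whose modular curves are rational. Only finitely many of them are congruence subgroups.

In higher dimension, moduli spaces uniformized by a complex ball have come in finite lists. Picard's example led to the configuration spaces of Terada, Deligne and Mostow [DM]. Allcock, Carlson and Toledo added the moduli space of cubic surfaces [ACT1], and Matsumoto and Terasoma inverted its period map by eighty theta constants [MT]. Cubic threefolds give an example of dimension ten [ACT2], [LS].

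All these spaces are unirational, so one would like to know how many ball quotients are covered by rational curves. For groups of lattice automorphisms, the known results point to finiteness: see Ma [Ma] for orthogonal groups, and [HMY], [HM] for unitary groups. In very low dimension, infinite towers arise from isogenies, as in Hirzebruch's surfaces [Hi], or from forgetful maps of configuration spaces. We know of no infinite family of uniruled ball quotients of dimension at least five in the literature.

In this paper we prove that **there are infinitely many uniruled ball quotients, of unbounded volume, in every dimension $n$ with $3\le n\le 11$** (Theorem 5.1). In dimension eight we obtain infinitely many rationally connected ball quotients, and infinitely many lattices generated by complex reflections. The latter result is a complex counterpart of Allcock's theorem on hyperbolic Coxeter groups [A2].

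Dimension eight has a special structure, which we determine (Theorem 4.1). The Eisenstein Picard modular variety of this dimension carries a pencil given by an explicit power series. The mirrors of the vectors of norm one form an entire fibre. Outside this fibre there is exactly one critical point, corresponding to the lattice $E_8$. The general fibre is birational to a Fano variety.

Our basic tool is the gradient of a theta function. We work with the abelian varieties of [MT], in arbitrary dimension, and differentiate their theta functions at $\sqrt{-3}$-torsion points. The result is a closed $1$-form on the ball. That such derivatives give $1$-forms is due to Shimura [Sh]. We show that these particular forms are fixed by many reflections, and that all these reflections survive in the coverings defined by the periods. The use of ramification to prove uniruledness or the Fano property follows Gritsenko–Hulek [GH] and Maeda–Odaka [MO].

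The paper is arranged as follows. In Section 2 we construct the forms. In Section 3 we compute the degrees of mirror divisors and find all zeros of a theta constant in dimension seven. In Section 4 we describe the pencil in dimension eight. In the last section we state and prove the main theorem, and apply it to reflection groups.

We close with the limits of these results. In each dimension our groups are commensurable with one another, so no new commensurability class is obtained. We do not prove unirationality, and we do not identify the new quotients with moduli spaces of varieties. The bound $11$ is where our estimate stops; we do not know whether it is sharp.

**Notations.**

- $\omega=e^{2\pi i/3}$, $\mathcal E=\mathbf Z[\omega]$ and $\kappa=2\pi/\sqrt3$.
- $\mu_6$ is the group of units of $\mathcal E$.
- $\sigma(u)=\sum s_ku^k=u-g_3u^7/840+\cdots$ is the Weierstrass sigma function of $\mathcal E$. Here $g_3\ne0$.
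- $a\cdot b=\sum a_ib_i$ for $a,b\in\mathbf C^n$.
- $e(X)$ is the topological Euler number of $X$.

## 2. Theta functions on the complex ball

### 2.1. Eisenstein lattices and their abelian varieties

Write the vectors of $V=\mathbf C^{n+1}$ as $u=(u_0,u')$, and put
$$\langle u,w\rangle=-u_0\bar w_0+u'\cdot\bar w'.$$
A point $x$ of the unit ball $\mathbf B_n\subset\mathbf C^n$ corresponds to the negative line through $(1,x)$.

Let $L\subset V$ be a unimodular $\mathcal E$-lattice and let $\Gamma=\Gamma_n$ be its unitary group. All such lattices are isometric [A1]. Unless otherwise stated, $L=\mathcal E^{n+1}$.

A vector $s\in L$ of norm $1$ (resp. $2$) is a *short* (resp. *long*) root. Its *mirror* is $s^\perp\cap\mathbf B_n$. A short root defines a reflection of order six. A long root defines the reflection $R_s(u)=u-\langle u,s\rangle s$. There are no other mirrors of reflections, because the norm of a primitive vector defining a reflection must divide $1-\zeta$ for some $1\ne\zeta\in\mu_6$.

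Let $D_1$ and $D_2$ be the sums of all short and all long mirrors. Distinct short mirrors that meet have orthogonal roots, so $D_1$ has normal crossings. By the uniqueness of $L$, the group $\Gamma$ is transitive on ordered sets of $k$ mutually orthogonal short roots.

Let $y=(z,t)\in\mathbf C^n\times\mathbf C$. For $x\in\mathbf B_n$ and $u\in V$ put
$$p_x(u)=(u'-u_0x,\ \bar u_0-x\cdot\bar u'),\qquad \ell_u(y)=\bar u'\cdot z+u_0t.$$
The torus $A_x=\mathbf C^{n+1}/p_x(L)$ is principally polarized by $E=\frac2{\sqrt3}\,\mathrm{Im}\langle\ ,\ \rangle$. For $n=4$ these are the abelian varieties of [MT].

Put $X_u=p_x(u)\cdot\partial_y-\kappa\ell_u$ and $T_u=\exp X_u$. Explicitly,
$$(T_uf)(y)=\exp\big(-\kappa\,\ell_u(y+\tfrac12p_x(u))\big)\,f(y+p_x(u)).$$
We have $[X_u,X_w]=-2\pi iE(u,w)$. A *theta function* of $A_x$ is an entire function $f$ such that
$$T_uf=(-1)^{\langle u,u\rangle}f\qquad(u\in L).$$
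These functions form a line. At $x=0$ it is spanned by $\sigma(z_1)\cdots\sigma(z_n)\sigma(t)$.

### 2.2. The heat equation and the transformation formula

Write $g\in U(V)$ as $gu=(du_0+b\cdot u',\ cu_0+Au')$. Put
$$j=d+b\cdot x,\qquad gx=(c+Ax)/j,\qquad Jz=Az-(b\cdot z)\,gx,$$
$$g_x(z,t)=(Jz,\ t/j),\qquad Q(z,t)=t\,(b\cdot z)/j.$$
Then $d(gx)=J\,dx/j$ and $\det g_x=j^{-2}\det g$. The next proposition expresses two classical properties of Riemann's theta function in these coordinates.

**Proposition 2.1.** *For each unimodular $L$ there is a holomorphic function $\theta=\theta_L(x;y)$ which spans the theta functions of every $A_x$ and has the following properties. Put $\theta_{L,v}=T_v\theta_L$ for $v\in V$.*

1. *For $1\le i\le n$, we have $\kappa\,\partial_{x_i}\theta_{L,v}=\partial_{z_i}\partial_t\theta_{L,v}$.*
2. *For $g\in U(V)$ there is a constant $\chi$, with $\chi^8=(\det g)^{-4}$, such that*
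$$\theta_{gL,gv}(gx;g_xy)=\chi\,j\,e^{\kappa Q(y)}\,\theta_{L,v}(x;y).$$

*Proof.* Choose a symplectic basis $A_k,B_k$ of $L$. Let $\Omega(x)$ be the matrix with columns $p_x(B_k)$, and let $H$ be the matrix whose columns are the coefficients of the $\ell_{B_k}$. The matrix $S=\kappa H\Omega^{-1}$ is symmetric. The Gaussian
$$G=(\det\Omega)^{-1/2}\exp(\tfrac12\,{}^tySy)$$
spans the functions of $y$ annihilated by all $X_{B_k}$. Define $\theta$ to be $G$ times Riemann's theta function of $\Omega^{-1}y$, with the half-integral characteristic determined by $(-1)^{\langle u,u\rangle}$. This is a locally uniformly convergent sum of constant multiples of translates $T_uG$.

Put $\mathcal D_i=\kappa\partial_{x_i}-\partial_{z_i}\partial_t$. Direct differentiation gives $[\mathcal D_i,X_u]=0$. Hence $\mathcal D_iG$ is $G$ times a function of $x$. This function is zero, as one sees by setting $y=0$ and using
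$$\partial_{x_i}\log\det\Omega=-2S_{z_i,t}/\kappa.$$
This proves (1).

For (2), put $p=p_x(u)$. The definitions give
$$p_{gx}(gu)=g_xp,\qquad \ell_{gu}(g_xy)=\ell_u(y)+Q(y+p)-Q(y)-Q(p).$$
Thus the operator $f\mapsto e^{-\kappa Q}\,f\circ g_x$ intertwines $T_{gu}$ at $gx$ with $T_u$ at $x$. It sends the Gaussian of the basis $gA_k,gB_k$ to $(\det g_x)^{-1/2}G$. This proves (2) when $gL$ is given that basis. By the transformation formula [I], a change of symplectic basis multiplies $\theta$ by an eighth root of unity. ∎

A solution of (1) is determined by its restriction to $x=0$. Writing $\theta^{(n)}$ for the function of $\mathcal E^{n+1}$, we therefore have, up to a nonzero constant,
$$\theta^{(n)}(x_1,\dots,x_{n-1},0;z,t)=\sigma(z_n)\,\theta^{(n-1)}(x_1,\dots,x_{n-1};z_1,\dots,z_{n-1},t).\tag{2.1}$$

### 2.3. Differential forms defined by theta functions

Let $v\in\frac1{\sqrt{-3}}L$, write $\theta_v=\theta_{L,v}$, and let $\Gamma_v$ be the stabilizer of $v$ modulo $L$. Changing $v$ by an element of $L$ multiplies $\theta_v$ by a root of unity. So Proposition 2.1 gives a character $\chi_v$ of finite order such that
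$$\theta_v(\gamma x;\gamma_xy)=\chi_v(\gamma)\,j\,e^{\kappa Q(y)}\,\theta_v(x;y)\qquad(\gamma\in\Gamma_v).\tag{2.2}$$
Define
$$\psi_v=\sum_{i=1}^n\frac{\partial\theta_v}{\partial z_i}(x;0)\,dx_i.$$

**Proposition 2.2.**

1. *The form $\psi_v$ is closed, and $\gamma^*\psi_v=\chi_v(\gamma)\psi_v$ for $\gamma\in\Gamma_v$.*
2. *If $s$ is a long root with $\langle v,s\rangle\in\mathcal E$, then $R_s\in\Gamma_v$ and $\chi_v(R_s)=1$.*
3. *If $v=\frac1{\sqrt{-3}}(1,0,1,\dots,1)$, then $\psi_v\ne0$.*

*Proof.* (1) By the heat equation, $\partial_{x_k}\partial_{z_i}\theta_v$ is symmetric in $i$ and $k$. For the second assertion, differentiate (2.2) in $z$ at $y=0$ and use $d(\gamma x)=J\,dx/j$.

(2) Clearly $R_s\in\Gamma_v$. Let $x$ lie on the mirror of $s$. For $\gamma=R_s$ we have $j=1$. On the hyperplane $p_x(s^\perp)$, the map $\gamma_x$ is the identity and $Q=0$.

Suppose $\chi_v(R_s)\ne1$. Then (2.2) shows that the divisor of $\theta_v$ in $A_x$ contains the abelian divisor defined by this hyperplane. The abelian divisor has intersection number $[L:\mathcal Es\oplus(L\cap s^\perp)]=4$ with the elliptic curve defined by $s$. The whole theta divisor has degree $\langle s,s\rangle=2$ on that curve. This is impossible, since effective divisors on $A_x$ are nef.

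(3) Here $\theta_v(0;z,t)$ is $\sigma(z_1)$ times a function which does not vanish at the origin. ∎

Let $F_v$ be the primitive of $\psi_v$ with $F_v(0)=0$. When $\psi_v\neq0$, the relation
$$F_v(\gamma x)=\rho_v(\gamma)F_v(x)$$
defines a homomorphism $\rho_v$ from $\Gamma_v$ to the affine group of $\mathbf C$. Its linear part is $\chi_v$. The scalars in $\Gamma_v$ lie in its kernel. So do the reflections of Proposition 2.2(2), since they have fixed points.

## 3. Degrees of mirror divisors

### 3.1. Siegel's formula

A modular form of weight $k$ satisfies $f(\gamma x)=j^kf(x)$ on a subgroup of finite index. Let $\lambda$ be the class of the bundle of forms of weight one. It is represented by $-\frac i{2\pi}\partial\bar\partial\log(1-|x|^2)$, and the canonical class of a torsion free quotient is $(n+1)\lambda$.

Assume $n\ge2$. For a divisor $D$ on $\mathbf B_n$ invariant under a subgroup of finite index, put
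$$\deg D=D\cdot\lambda^{n-1}/\lambda^n.$$
This is computed on the Baily–Borel compactification of any sufficiently small quotient, or equivalently by integration [Mu]. The class $\lambda$ is ample there, and the boundary is finite. Thus a nonzero effective divisor has positive degree, and the divisor of a form of weight $k$ has degree $k$.

**Proposition 3.1.** *Let $m\in\{1,2\}$. Choose $N$ classes of norm $m$ in $L/\sqrt{-3}L\simeq\mathbf F_3^{n+1}$, forming a set stable under $-1$. Let $D$ be the sum of the mirrors of the roots of norm $m$ in these classes. Then*
$$\deg D=\frac{m^n\kappa^{n+1}}{6\,n!}\cdot\frac N{3^n}\cdot\epsilon_m\prod_{p\ne3}\Big(1-\Big(\frac p3\Big)^{n+1}p^{-n-1}\Big),$$
*where $\epsilon_1=1$ and $\epsilon_2=1-(-2)^{-n}$.*

*Proof.* We use Siegel's formula for the indefinite group $SU(V)$ [W]. Average, over a congruence quotient of this group, the number of our roots in a translate of a compact subset of the quadric $\langle s,s\rangle=m$. The formula says that the result is the measure of that subset times the product $\mathfrak S$ of the local densities. The measure is Lebesgue measure, with $L$ of covolume one, divided by $d\langle s,s\rangle$.

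Take the subset $|s_0|^2\le\varepsilon$. Its measure is asymptotic to $\kappa^{n+1}m^{n-1}\varepsilon/(n-1)!$ as $\varepsilon\to0$. Each mirror has six roots, and the condition on $s_0$ defines a tube of squared radius asymptotic to $\varepsilon/m$ about the mirror. The average is therefore asymptotic to $6n(\varepsilon/m)\deg D$. This gives the first factor.

The remaining factors form $\mathfrak S$. All local solutions are primitive, so Hensel's lemma reduces each density to a count modulo $p$. At $p=3$ the density is $N/3^n$. For $p\nmid3m$ it is $1-(\frac p3)^{n+1}p^{-n-1}$. For $p=m=2$ one counts the nonzero isotropic vectors of $\mathbf F_4^{n+1}$, which gives the additional factor $\epsilon_2$. ∎

For $D_1$ we have $N=3^n-(-3)^{\lfloor n/2\rfloor}$. The Euler product is a special value of a Dirichlet series, and we obtain the following table.

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
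| $\deg D_1$ | 6 | 5 | 4 | 3 | 2 | 1 | $360/809$ |

For $n=4$ the formula gives $\deg D_1=4$ and $\deg D_2=75$. These are the weights of the two Borcherds products of Allcock and Freitag [AF].

**Corollary 3.2.** *Let $3\le n\le11$, and let $v$ be as in Proposition 2.2(3). Let $D_{2,v}$ be the sum of the mirrors of the long roots $s$ with $\langle v,s\rangle\in\mathcal E$. Then $\deg D_{2,v}>n+1$.*

*Proof.* The condition on $s$ defines a hyperplane of $\mathbf F_3^{n+1}$. The quadratic form has rank $d\ge n-1$ on it. Hence $N\ge3^{n-1}(1-3^{-\lfloor d/2\rfloor})$, and
$$\mathfrak S\ge\frac{(1-3^{-\lfloor (n-1)/2\rfloor})(1-2^{-n})}{3\,\zeta(n+1)}.$$
This exceeds $1/6$ for $n\ge3$, and exceeds $0.33$ for $n=11$. For $n=3,\dots,11$, the numbers $2^n\kappa^{n+1}/(6\,n!)$ exceed
$$38,\ 69,\ 101,\ 122,\ 126,\ 115,\ 92,\ 67,\ 44$$
respectively. The corollary follows. ∎

### 3.2. Zeros of the theta constant in dimension seven

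**Proposition 3.3.** *The divisor of $f(x)=\theta^{(7)}(x;0)$ is exactly $D_1$.*

*Proof.* By (2.2), $f$ is a modular form of weight one. By the heat equation, $\partial_{x_1}\cdots\partial_{x_7}f(0)$ is a nonzero multiple of $\sigma^{(7)}(0)=-6g_3$, so $f\ne0$. By (2.1), $f$ vanishes on one short mirror, and hence on all of them. The effective divisor $\operatorname{div}f-D_1$ has degree $1-1=0$, so it is zero. ∎

### 3.3. A modular form in dimension eight

**Lemma 3.4.** *For $n=8$ there is a modular form $\Psi$ of some weight $k$ with divisor $aD_1+bD_2$, where $a\ge0$, $b>0$ and $k>9b$.*

*Proof.* With the form $\mathrm{Tr}\langle\ ,\ \rangle$, the lattice $L$ is even of signature $(16,2)$, and its dual is $\frac1{\sqrt{-3}}L$. Put $M=A_2\oplus E_8(3)$. The discriminant forms of $L$ and $M$ are quadratic spaces of dimension nine over $\mathbf F_3$, with signatures $14$ and $10$ modulo $8$. They are therefore opposite, and $L\oplus M$ glues to $II_{26,2}$.

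The quasi-pullback of Borcherds' form $\Phi_{12}$ [BKPS] is a nonzero holomorphic modular form on the domain of $L$. Its divisor is the sum of the hyperplanes orthogonal to those projections of roots of $II_{26,2}$ which have positive norm. Restrict it to $\mathbf B_8$, which lies in none of these hyperplanes.

Such a projection is $s/\sqrt{-3}$ with $s\in L$ and $0<\frac23\langle s,s\rangle\le2$. If $\langle s,s\rangle=3$, the projection is the root itself, and it is then a short root of $L$. So the restricted form vanishes only on short and long mirrors. Its multiplicity on the mirror of a long root $s$ depends only on $s$ modulo $\sqrt{-3}$. This multiplicity is positive for some class, since $A_2^*$ has vectors of norm $2/3$.

By strong approximation, $\Gamma$ is transitive on the classes of norm $2$ in $L/\sqrt{-3}L$. Hence the product of the translates of our form under $\Gamma$, modulo a subgroup of finite index, has divisor $aD_1+bD_2$ with $b>0$. Its weight is at least $b\deg D_2$, and $\deg D_2>100$ by Proposition 3.1. ∎

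## 4. The pencil on the ball of dimension eight

In this section $n=8$ and $v=0$, and we omit the subscript $v$. Scale $\theta$ so that $\theta(0;z,t)=\sigma(z_1)\cdots\sigma(z_8)\sigma(t)$. The heat equation gives the Taylor series
$$F(x)=\kappa\sum_{k_1,\dots,k_8\ge1}(|k|-1)!\ s_{|k|-1}\prod_{i=1}^8s_{k_i}\Big(\frac{x_i}\kappa\Big)^{k_i},\qquad |k|=\sum k_i.$$
It converges on $\mathbf B_8$, and its first term is $-6g_3\kappa^{-7}x_1\cdots x_8$.

An *$E_8$-point* is the line through a vector of norm $-1$ in $L$ whose orthogonal complement is isometric to $E_8\otimes\mathcal E$. By the uniqueness of $L$, these points exist and form one $\Gamma$-orbit.

**Theorem 4.1.** *There is a lattice $\Pi\subset\mathbf C$, homothetic to $\mathcal E$, with the following properties.*

1. *$\rho(\Gamma)=\Pi\rtimes\mu_6$.*
2. *$F^{-1}(\Pi)=D_1$, with multiplicity one.*
3. *The critical points of $F$ outside $D_1$ are exactly the $E_8$-points, and they are nondegenerate.*
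4. *For general $c\in\mathbf C$, the quotient $(\ker\rho)\backslash F^{-1}(c)$ is the complement of finitely many points in a Fano variety with log terminal singularities.*

### 4.1. The special fibres

Choose a neat normal subgroup $\Gamma'\subset\ker\chi$ of finite index in $\Gamma$. Let $\bar X$ be the smooth toroidal compactification of $X=\Gamma'\backslash\mathbf B_8$.

A cusp is given by a primitive isotropic vector $u\in L$. The lattice $\Lambda=(L\cap u^\perp)/\mathcal Eu$ is positive definite and unimodular of rank seven. By Feit's classification [Fe], it is $\mathcal E^7$ or $\mathcal E\oplus K_{12}$. Here $K_{12}$ is the Coxeter–Todd lattice, which has no vector of norm one. Both types occur, by the uniqueness of $L$.

The boundary divisor $P$ at the cusp is an abelian variety with tangent space $\Lambda\otimes\mathbf R$. Its normal bundle $\nu$ is anti-ample. There are local coordinates $(w,q)$ with $w\in\Lambda\otimes\mathbf R$ and $P=\{q=0\}$. The short mirrors reaching $P$ have equations $\langle w,r\rangle=\text{constant}$, where $r$ runs through the vectors of norm one in $\Lambda$.

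The form $\psi$ descends to $X$ and extends to $\bar X$. Indeed, a subgroup of finite index in the centre of a cusp group consists of commutators, so $F$ has a Laurent expansion in $q$. For $k<0$, the coefficient of $q^k$ is a section of the anti-ample bundle $\nu^{-k}$, and so it vanishes.

Let $Z\subset\bar X$ be the union of the closure of the image of $D_1$ and the boundary divisors of type $\mathcal E^7$.

**Lemma 4.2.** *Near each of its points, $Z$ is a level set of a primitive of $\psi$, and the mirrors occur in it with multiplicity one. On a boundary divisor of type $\mathcal E\oplus K_{12}$, the restriction of $\psi$ is nonzero.*

*Proof.* By (2.1), along the mirror $x_8=0$ the form $\psi$ is a nonzero constant times $f\,dx_8$, with $f$ as in Proposition 3.3. Thus $F$ is constant on every short mirror. Its normal derivative there vanishes simply on the other short mirrors and nowhere else.

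At a point on $k$ short mirrors, with local equations $h_1,\dots,h_k$, we can write $F-c=h_1\cdots h_k\,h$. The description of the normal derivative shows that $h$ is a unit. This proves the lemma in $X$.

Now let $H=\{w_1=0\}$ be the closure of a short mirror near $P$, and let $P'$ be a component of $H\cap P$. The normal derivative $g=\partial F/\partial w_1|_H$ is a holomorphic function near $P'$. Its divisor is $a'P'$ plus the traces of the other short mirrors, for some $a'\ge0$.

Suppose $\Lambda=\mathcal E\oplus K_{12}$. No other short mirror meets $P'$. Since $\nu|_{P'}$ is anti-ample, $a'=0$. Hence $\psi|_P\ne0$, and the level set through $P'$ is the smooth divisor $H$.

Suppose $\Lambda=\mathcal E^7$. The translation invariant form $\psi|_P$ vanishes on all seven coordinate hyperplanes, so it is zero. Let $h$ be the primitive of $\psi$ near $P$ which vanishes on $P$. Write
$$\operatorname{div}h=aP+\bar D_1+R,$$
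where $R$ is effective and does not contain $P$. We have $a\le a'$. Restricting the divisors of $h$ and $g$ to $P'$ gives numerical equivalences
$$(a\nu+\bar D_1+R)|_{P'}\equiv0,\qquad (a'\nu+\bar D_1)|_{P'}\equiv0.$$
In the second we used that $P'$ has trivial normal bundle in $P$.

It follows that $R|_{P'}\equiv(a'-a)\nu|_{P'}$. But $R|_P$ is effective, hence nef, so $R|_{P'}\equiv0$. The semipositive Hermitian form of $R|_P$ therefore vanishes on every coordinate hyperplane, and must be zero. Thus $R$ does not meet $P$. ∎

*Proof of Theorem 4.1(1) and (2).* Let $Z_0$ be a connected component of $Z$. The local primitives of $\psi$ vanishing on $Z_0$ glue to a function near $Z_0$ whose zero set is $Z_0$. After shrinking its domain, this function is proper over a disc.

Its Stein factorization gives infinitely many disjoint connected effective divisors with proportional cohomology classes. Three such divisors on a smooth projective variety are multiples of fibres of a morphism to a curve [T]. So we obtain a morphism $\varphi:\bar X\to C$ with connected fibres, and $\psi$ is the pullback of a holomorphic form on $C$. Applying the argument to each $Z_0$ shows that every connected component of $Z$ is the support of a fibre.

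A boundary divisor of type $\mathcal E\oplus K_{12}$ is an abelian variety dominating $C$. Hence $C$ has genus one. The periods of $\psi$ therefore form a lattice $\Pi'$, with $C=\mathbf C/\Pi'$, and $\varphi$ is induced by $F$.

It follows that $\rho(\Gamma)$ is a crystallographic group. The reflections $x_8\mapsto\zeta x_8$, with $\zeta\in\mu_6$, multiply $F$ by $\zeta$. So $\rho(\Gamma)=\Pi\rtimes\mu_6$ for a lattice $\Pi$ stable under $\mu_6$. Since $\Gamma$ is transitive on short mirrors, $F(D_1)=\Pi$. Thus the fibres over $\Pi/\Pi'$ are exactly the components of $Z$. ∎

We call these the *special fibres*.

### 4.2. The remaining critical points

**Lemma 4.3.** *An $E_8$-point is a nondegenerate critical point of $F$ outside $D_1$. Its stabilizer in $\Gamma/\mu_6$ has order $3\,|W(E_8)|=2090188800$.*

*Proof.* The lattice $E_8\otimes\mathcal E$ has minimal norm two, and its automorphism group is generated by $\mu_6$ and $W(E_8)$ [Fe]. It remains to compute the derivatives of $F$.

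By Proposition 2.1(2), we may move the point to $x=0$, replacing $L$ by $\mathcal E\oplus(E_8\otimes\mathcal E)$. Then $\theta(0;z,t)=\Theta(z)\sigma(t)$. Up to a constant and a Gaussian factor,
$$\Theta(z)=\sum_{a\in E_8}\exp\big(\pi i\omega(a,a)+2\pi i(a,z)\big).$$
This series is even. Its value at $0$ is the Eisenstein series $E_4(\omega)=0$, and its Laplacian there is a nonzero multiple of $E_4'(\omega)\ne0$. Its Hessian is invariant under $W(E_8)$, so it is nondegenerate. By the heat equation, the Hessian of $F$ at $0$ is $\kappa^{-1}$ times that of $\Theta$. ∎

*Proof of Theorem 4.1(3).* We count the critical points by Euler numbers. All numbers attached to $X$ will be divided by the index of $\Gamma'$ in $\Gamma/\mu_6$.

Let $V_n$ be the orbifold volume $\lambda^n$ of $(\Gamma_n/\mu_6)\backslash\mathbf B_n$, with $V_0=1$. The normalization of the locus where $k$ short mirrors meet in $\mathbf B_n$ has volume $V_{n-k}/(6^kk!)$. In particular,
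$$V_{n-1}=6\,(\deg D_1)\,V_n\qquad(n\ge2).$$
The Eisenstein–Picard surface has orbifold Euler number $1/72$ (Holzapfel; see [P]), so $V_2=1/216$. Put $U=V_7/6$. The table in §3.1 gives
$$U=\frac1{1209323520},\qquad V_8=\frac{809}{360}\,U,\qquad \frac{V_{8-k}}{6^kk!}=\begin{cases}U/k&(1\le k\le7),\\ U/56&(k=8).\end{cases}$$

The logarithmic tangent bundle of a neat ball quotient of dimension $d$ has total Chern class $(1-\lambda)^{d+1}$ [Mu]. Its Euler number is therefore $(-1)^d(d+1)\lambda^d$. This gives
$$e(X)=9V_8=\frac{809}{40}\,U.$$
Inclusion and exclusion on the strata of $D_1$ give
$$e(Z\cap X)=-U\Big(\sum_{k=1}^7\frac{9-k}k+\frac1{56}\Big)=-\frac{4579}{280}\,U.$$

Write $\bar X_c$ for a fibre of $\varphi$ and put $X_c=\bar X_c\cap X$. Every nonspecial fibre is transverse to the boundary. A general fibre has trivial normal bundle, so
$$e(X_{\rm gen})=-\binom97\lambda^7\cdot\bar X_{\rm gen}.$$
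The special fibres add up to $\bar D_1$ plus boundary divisors, on which $\lambda$ is trivial. So if there are $r$ special fibres, then $r\,e(X_{\rm gen})=-36\,U$. Since $e(C)=0$, we obtain
$$\sum_{c\ {\rm nonspecial}}\big(e(X_c)-e(X_{\rm gen})\big)=\Big(\frac{809}{40}+\frac{4579}{280}-36\Big)U=\frac{81}{140}\,U=\frac1{2090188800}.\tag{4.1}$$

Each summand in (4.1) equals $e(\bar X_c)-e(\bar X_{\rm gen})$. Since the dimension is even, this is the degree of the top Chern class of $\Omega^1_{\bar X}$, localized at the zeros of $\psi$ on $\bar X_c$ [Fu, Example 14.1.5].

These zeros form a compact subscheme of $X$. The cotangent bundle is ample on it, because the hyperbolic metric has negative bisectional curvature. By the positivity theorem of Fulton and Lazarsfeld [Fu, Theorem 12.1], every connected component of this subscheme contributes a strictly positive amount, whatever its dimension.

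By Lemma 4.3, the $E_8$-points are isolated components, and they already contribute $1/2090188800$. So there are no other components. ∎

### 4.3. The general fibre

*Proof of Theorem 4.1(4).* Let $c$ be general. Let $S'$ be the normalization of the closure of $X_c$ in the Baily–Borel compactification. It is obtained from $\bar X_c$ by contracting the boundary divisors to points, which we call cusps. By adjunction, the log canonical class of $\bar X_c$ is $9\lambda$. Hence $K_{S'}=9\lambda$, the variety $S'$ is log canonical, and it is smooth outside the cusps.

The group $\ker\rho$ acts on $S'$ through a finite group. Let $\pi:S'\to S$ be the quotient. Since $c$ is general, a divisor of $S'$ with nontrivial inertia lies on a mirror. The short mirrors miss $X_c$, and all long reflections lie in $\ker\rho$. So the ramification divisor of $\pi$ is the trace $D_2'$ of $D_2$.

The form $\Psi$ of Lemma 3.4 has divisor $bD_2'$ on $S'$. Thus $D_2'$ is $\mathbf Q$-Cartier and
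$$\pi^*K_S=K_{S'}-D_2'=(9-k/b)\lambda.$$
Hence $-K_S$ is ample.

Long mirrors pass through every cusp of the Baily–Borel compactification, so $\Psi$ vanishes at all of them. Therefore $D_2'$ contains the cusps of $S'$. Subtracting $D_2'$ from $K_{S'}$ decreases no log discrepancy, and it strictly increases those over the cusps. All log discrepancies of $(S',-D_2')$ are thus positive, and $S$ is log terminal. ∎

## 5. Infinite families of ball quotients

### 5.1. The main theorem

We use the notation of §2.3:

- $F_v$ is the primitive of the theta gradient $\psi_v$.
- $\rho_v$ is the affine representation of $\Gamma_v$ defined by $F_v$.
- For a subgroup $\Delta$ of finite index in $\rho_v(\Gamma_v)$, the variety $X_\Delta$ is the Baily–Borel compactification of $\rho_v^{-1}(\Delta)\backslash\mathbf B_n$.

The hyperbolic volume of $X_\Delta$ is proportional to the index of $\Delta$.

**Theorem 5.1 (Main Theorem).**

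1. *Let $3\le n\le11$ and $v=\frac1{\sqrt{-3}}(1,0,1,\dots,1)$. The group $\rho_v(\Gamma_v)$ has subgroups $\Delta$ of arbitrarily large finite index, and every $X_\Delta$ is uniruled.*
2. *Let $n=8$ and $v=0$, so that $\rho_v(\Gamma_v)=\Pi\rtimes\mu_6$. If $\Delta\not\subset\Pi$, then $X_\Delta$ is rationally connected. If $\Delta\subset\Pi$, then the maximal rationally connected quotient of $X_\Delta$ is the elliptic curve $\mathbf C/\Delta$.*

*In particular, there are uniruled ball quotients of arbitrarily large volume in each of these dimensions. In dimension eight there are rationally connected ones of arbitrarily large volume, and the uniruled ones fall into infinitely many birational classes.*

### 5.2. Proof of Theorem 5.1

(1) The function $F_v$ is not constant, by Proposition 2.2(3). If $\rho_v(\Gamma_v)$ were finite, $F_v$ would descend to a ball quotient of finite volume. It would then extend over the finitely many cusps of the normal compactification, and so be constant. Hence $\rho_v(\Gamma_v)$ is infinite. Its translations form a finitely generated free abelian subgroup of finite index, so it has subgroups of arbitrarily large finite index.

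For every $\Delta$, the group $\rho_v^{-1}(\Delta)$ contains the reflections of Proposition 2.2(2). So the ramification divisor of $\mathbf B_n\to X_\Delta$ contains $D_{2,v}$. By the Hurwitz formula and Corollary 3.2,
$$K_{X_\Delta}\cdot\lambda^{n-1}\le(n+1-\deg D_{2,v})\,\lambda^n<0.$$
General complete intersection curves for a large multiple of $\lambda$ lie in the smooth locus of $X_\Delta$. They form a covering family on which the canonical class is negative. By the theorem of Miyaoka and Mori [MM], $X_\Delta$ is uniruled.

(2) The function $F$ induces a dominant rational map from $X_\Delta$ to the curve $\Delta\backslash\mathbf C$. Its general fibre is birational to $(\ker\rho)\backslash F^{-1}(c)$. Log terminal Fano varieties are rationally connected [Z], so this fibre is rationally connected by Theorem 4.1(4).

If $\Delta\not\subset\Pi$, the base is $\mathbf P^1$, and $X_\Delta$ is rationally connected by the theorem of Graber, Harris and Starr [GHS]. This applies to $\Delta=m\Pi\rtimes\mu_6$, which has index $m^2$.

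If $\Delta\subset\Pi$, the base is an elliptic curve, and it is the maximal rationally connected quotient. These curves have infinitely many $j$-invariants. ∎

**Remark 5.2.** Only finitely many of the groups $\rho_v^{-1}(\Delta)$ are congruence subgroups. Indeed, $SU(V)\cap\ker\rho_v$ is an infinite normal subgroup of a lattice, so it is Zariski dense. By strong approximation [We], its congruence closure has finite index.

### 5.3. Lattices generated by reflections

**Corollary 5.3.** *Let $n=8$ and $m\ge1$. The complex reflections in $\rho^{-1}(m\Pi\rtimes\mu_6)$ generate a subgroup of finite index. Hence $PU(8,1)$ contains lattices generated by complex reflections, of arbitrarily large covolume.*

*Proof.* We work modulo scalars. Put $N=\ker\rho$, and let $R\subset N$ be the normal subgroup generated by the long reflections.

Every fibre of $X\to C$ contains a point where the map is smooth, and the general fibre is connected. So the sequence
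$$\pi_1(X_c)\to\Gamma'\to\Pi'\to0$$
is exact [N, Lemma 1.5]. It follows that $F^{-1}(c)$ is connected for general $c$.

The map $R\backslash F^{-1}(c)\to N\backslash F^{-1}(c)$ is thus a connected Galois covering with group $N/R$. By §4.3 it is unramified in codimension one. By purity it is unramified over the smooth locus of $S$, away from the finitely many cusps. The smooth locus of a log terminal Fano variety has finite fundamental group [Br]. Hence $N/R$ is finite.

By Theorem 4.1, each point of $m\Pi$ is the value of $F$ on some short mirror. The reflection of order six in that mirror acts on $\mathbf C$ as a rotation of order six about the point. These rotations generate $m\Pi\rtimes\mu_6$. So the reflection subgroup of $\rho^{-1}(m\Pi\rtimes\mu_6)$ maps onto $m\Pi\rtimes\mu_6$ and contains $R$. Its index is at most $|N/R|$. ∎
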